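\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\skel}{Skel}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Stress}{{\mathcal S}}
\newcommand{\eps}{\varepsilon}

\title{Reconstructing arbitrary convex polytopes from the affine stresses on their boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kalai conjectured in 1994 that the $(k-1)$-skeleton and the space of affine $k$-stresses determine the combinatorial type of a simplicial polytope. With stresses regarded as polynomials, we prove a form of this statement for all convex polytopes and all $k$. The face lattice is determined by the sets of at most $k$ vertices that lie in a common facet, together with the affine $k$-stresses supported on these sets. The proof rests on a monotone energy attached to a missing face and on the decomposition theorem for fans. We also show that a sign conjecture, proposed by Novik and Zheng as a route to Kalai's conjecture, fails for every $k\geq 3$.
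\end{abstract}

\section{Introduction}

How much does one need to know about a convex $d$-polytope in order to recover its face lattice? Two classical answers apply to every polytope. One is the $(d-2)$-skeleton, and no smaller skeleton will do \cite[Chapter 12]{Gru}. The other is the space of affine dependencies among the vertices, that is, the Gale diagram \cite[Chapter 6]{Ziegler}. For simplicial polytopes the first answer can be improved: Perles (unpublished) and Dancis \cite{Dancis} showed that the $\lfloor d/2\rfloor$-skeleton suffices.

Affine dependencies form the degree one part of the theory of affine stresses \cite{Lee}, and a simplicial $d$-polytope has no nonzero affine stresses of degree greater than $d/2$. Kalai \cite[Conjecture 7]{Kalai} proposed to interpolate between Gale duality and the Perles--Dancis theorem. We use the formulation of \cite[Conjecture 1.1]{NZ2}, in which a $k$-stress is a polynomial of degree $k$.

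\begin{conjecture}\label{conj:Kalai}
For $2\leq k\leq d/2$, the combinatorial type of a simplicial $d$-polytope can be recovered from its $(k-1)$-skeleton and its space of affine $k$-stresses.
\end{conjecture}

Novik and Zheng \cite{NZ} proved this for $k=2$ and for $k$-neighborly polytopes. They later treated polytopes without missing faces of dimension $\geq d-2k+2$ \cite{NZ2}. Murai, Novik, and Zheng \cite{MNZ} recovered even the affine type when $d>2k$ and there are no missing faces of dimension $\geq d-k+1$. All of these results concern simplicial polytopes.

The purpose of this paper is to show that Kalai's principle, like Gale duality itself, holds for every convex polytope. Let $\N(P)$ be the simplicial complex of all sets of vertices of $P$ that lie in a common facet, and let $\Stress_k(P)$ be the space of affine $k$-stresses supported on $\N(P)$. If $P$ is simplicial, these are the boundary complex and the usual stress space.

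\begin{theorem}\label{thm:main}
Let $k\geq1$, and let $P$ and $P'$ be convex polytopes whose vertices are labeled by the same set. If
\[
\skel_{k-1}\N(P)=\skel_{k-1}\N(P')\quad\text{and}\quad \Stress_k(P)=\Stress_k(P'),
\]
then the labeling is a combinatorial equivalence between $P$ and $P'$.
\end{theorem}

No assumption is made on the faces, the missing faces, or the dimensions of $P$ and $P'$. The simplicial case is Conjecture \ref{conj:Kalai}. For $k=2$ the theorem says that any polytope is determined by the graph joining vertices that share a facet, together with the equilibrium stresses of this framework. The use of $\N(P)$ is essential: an example in Section 4 shows that stresses on the actual faces do not suffice.

The approach of \cite{NZ} is to recognize a missing face from the signs of a stress around one of its subsets. The strongest conjecture made there, \cite[Conjecture 4.6]{NZ}, was proved for $k=2$, but we show that it is false for every $k\geq3$ (Theorem \ref{thm:signs}). We instead attach to a missing face an \emph{energy}, which is a function on the cone of strictly convex functions on a triangulation of $\partial P$. The Hodge--Riemann relations in vertex links make this energy strictly monotone. A non-simplicial polytope lies on the boundary of the cone, and we use the decomposition theorem to compute the limit of the energy there. A counterexample to Theorem \ref{thm:main} would make the limit constant in a direction in which it has to decrease.

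Our proof uses all coefficients of a stress. For $k=2$ they are determined by the weights on the edges. For $k\geq3$ we do not settle the stronger statements considered in \cite{NZ}, in which only the squarefree coefficients, or only their signs, are given.

Sections 2 and 3 contain background on polytopes, stresses, and Lefschetz theorems. In Section 4 we reduce Theorem \ref{thm:main} to a statement about one missing face, and in Section 5 we prove that statement. Section 6 contains the counterexample.

\section{Basics on polytopes and nerve complexes}

Throughout, $P\subset\R^d$ is a $d$-polytope with vertices $p(v)$, $v\in V$. For $U\subseteq V$ we abbreviate $\conv\{p(v):v\in U\}$ to $\conv(U)$. The \emph{nerve complex} of $P$ is
\[
\N(P)=\{U\subseteq V:\ \conv(U)\subseteq\partial P\}.
\]
It is the nerve complex of the polar polytope in the sense of Ayzenberg and Buchstaber \cite{AB}. Its maximal faces are the vertex sets of the facets of $P$, so it determines the face lattice. If $U\notin\N(P)$, then the relative interior of $\conv(U)$ lies in the interior of $P$.

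For a simplicial complex $\Gamma$ on $V$, we write $\skel_i\Gamma$ for the complex of faces with at most $i+1$ elements, $\Gamma[U]$ for the subcomplex induced by $U$, and $\lk(F)$ for the link of a face $F$. The simplex on a set $F$ is denoted by $\overline F$, and the join by $*$.

\begin{definition}
A \emph{missing face} of $P$ is a polytope $C=\conv(M)$, where $M\subsetneq V$ and $M\notin\N(P)$, all of whose proper faces are faces of $P$. It is \emph{simplicial} if its proper faces are simplices. We do not require $C$ itself to be a simplex.
\end{definition}

A function $y:V\to\R$ is \emph{affine} (for $P$) if it comes from an affine function on $\R^d$. It is \emph{$P$-linear} if it agrees with an affine function on the vertex set of each facet. A $P$-linear function extends uniquely to a continuous function on $\partial P$ that is affine on each face.

\begin{lemma}\label{lm:nerve}
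Let $y\geq0$ be $P$-linear, and let $M\subsetneq V$ and $Z\subset\partial P$ be its zero sets on $V$ and on $\partial P$. Then $\partial P\setminus Z$ is homotopy equivalent to $\N(P)[V\setminus M]$.
\end{lemma}

\begin{proof}
For small $\eps>0$, the space $\partial P\setminus Z$ deformation retracts onto $\{y\geq\eps\}$. Cover the latter by its intersections with the facets $\sigma$ of $P$, and cover $\N(P)[V\setminus M]$ by the simplices on the sets $V(\sigma)\setminus M$. In both covers all nonempty intersections are contractible. In both, the members indexed by a family of facets intersect exactly when these facets have a common vertex outside $M$. The nerve theorem completes the proof.
\end{proof}

\section{Basics on stress spaces and the Lefschetz theory of fans}

\subsection{Affine stresses}

Let $\R[X]=\R[x_v:v\in V]$. We identify a function $y:V\to\R$ with the linear form $\sum_v y(v)x_v$, and we put $\partial_y=\sum_v y(v)\,\partial/\partial x_v$. The affine functions are spanned by the coordinate functions $\theta_1,\dots,\theta_d$ of $p$ and by $\ell=\sum_v x_v$.

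A polynomial is \emph{supported on} a complex $\Gamma$ if the variables in each of its monomials form a face of $\Gamma$. An \emph{affine $k$-stress} on $\Gamma$ is a homogeneous polynomial $\lambda$ of degree $k$, supported on $\Gamma$, such that $\partial_h\lambda=0$ for every affine function $h$. These polynomials form a vector space $\Stress_k(\Gamma,p)$, and we set $\Stress_k(P)=\Stress_k(\N(P),p)$. The \emph{weight} $\lambda_H$ of a $k$-set $H$ is the coefficient of $\prod_{v\in H}x_v$ in $\lambda$. The linear forms annihilated by all the operators $\partial_h$ are the affine dependencies of $p$.

Let $I_\Gamma$ be the Stanley--Reisner ideal of $\Gamma$. Under the perfect pairing given by differentiation, $\Stress_k(\Gamma,p)$ is the orthogonal complement of the degree $k$ part of $I_\Gamma+(\theta_1,\dots,\theta_d,\ell)$. Thus, if $A(\Gamma)=\R[X]/(I_\Gamma+(\theta_1,\dots,\theta_d))$, then for every $y:V\to\R$,
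\begin{equation}\label{eq:dual}
\partial_y\Stress_k(\Gamma,p)=0\quad\Longleftrightarrow\quad y\,A(\Gamma)_{k-1}\subseteq \ell\,A(\Gamma)_{k-1}.
\end{equation}

\subsection{The Hodge--Riemann relations}

Assume that the origin lies in the interior of $P$. The $P$-linear functions are then the conewise linear functions on the fan of cones over the faces of $P$. We call such a function \emph{$P$-convex} if it is strictly convex on this fan. The $P$-convex functions form an open cone in the space of $P$-linear functions, and this cone contains $\ell$.

Let $\omega:V\to\R$ be a function that is not affine on any affinely dependent subset of a facet. Using $\omega$ as a height function on each face gives a regular triangulation $\Sigma\subseteq\N(P)$ of $\partial P$ with vertex set $V$. The cones over its faces form a complete simplicial fan. We call a function \emph{$\Sigma$-convex} if its conewise linear extension is strictly convex on this fan. Such functions form an open convex cone in $\R^V$. If $L$ is $P$-convex, then $L+\eps\omega$ is $\Sigma$-convex for all small $\eps>0$.

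The ring $\R[X]/I_\Sigma$ is the ring of conewise polynomial functions on the simplicial fan. Its quotient $A=A(\Sigma)=A_0\oplus\dots\oplus A_d$ carries an isomorphism $\deg:A_d\to\R$ that is positive on the monomials of facets, and the pairings $A_i\times A_{d-i}\to\R$, $(\alpha,\alpha')\mapsto\deg(\alpha\alpha')$, are perfect. We need McMullen's theorem \cite{McM} (see also \cite{FK}) for $\Sigma$ and for its vertex links.

\begin{theorem}\label{thm:HR}
Let $L$ be $\Sigma$-convex.
\begin{enumerate}
\item For $2i\leq d$, the map $L^{d-2i}:A_i\to A_{d-i}$ is an isomorphism, and $\deg(L^d)>0$.
\item Let $2i\leq d-1$, $u\in V$, and $\beta\in A_i$. If $x_uL^{d-2i}\beta=0$, then
\[
(-1)^i\deg(x_uL^{d-2i-1}\beta^2)\geq0,
\]
with equality only if $x_u\beta=0$.
\end{enumerate}
\end{theorem}

Part 2 is the Hodge--Riemann inequality for the link of $u$, whose algebra is the quotient of $A$ by the annihilator of $x_u$.

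\subsection{The decomposition theorem}

If $P$ is not simplicial, then $\ell$ is not $\Sigma$-convex and Theorem \ref{thm:HR} can fail for it. The following known results take its place. We write $A^{(\leq s)}$ for $\bigoplus_{r\leq s}A^{(r)}$.

\begin{theorem}\label{thm:dec}
There is a decomposition $A=\bigoplus_{s\in\mathbb Z}A^{(s)}$ into graded subspaces with the following properties.
\begin{enumerate}
\item Each $A^{(s)}$ is stable under multiplication by $P$-linear functions.
\item If $L$ is $P$-convex and $2i\leq d+s$, then $L^{d+s-2i}:A^{(s)}_i\to A^{(s)}_{d+s-i}$ is an isomorphism.
\item If $s\neq0$, then every element of $A^{(s)}$ is represented by a conewise polynomial function that vanishes on those proper faces of $P$ that are simplices.
\item We have $\omega A^{(s)}\subseteq A^{(\leq s+2)}$. If $\omega_+:A^{(s)}\to A^{(s+2)}$ denotes the top component of multiplication by $\omega$, then $\omega_+^s:A^{(-s)}\to A^{(s)}$ is an isomorphism for all $s\geq0$.
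\item The orthogonal complement of $A^{(\leq-1)}$ under the pairing given by $\deg$ is $A^{(\leq0)}$.
\end{enumerate}
\end{theorem}

We indicate how this formulation is obtained from the literature. Regard the $\Sigma$-conewise polynomial functions as a sheaf on the face fan of $P$. By the decomposition theorem \cite{BBFK,BL}, it splits as $\bigoplus_\tau W_\tau\otimes\mathcal L_\tau$ over the conewise polynomial functions of the face fan. Here $\tau$ runs over the cones, $W_\tau$ is a graded vector space, and $\mathcal L_\tau$ is the minimal extension sheaf based at $\tau$. The stalks of $\mathcal L_\tau$ vanish at cones not containing $\tau$. Hence $A=\bigoplus_\tau W_\tau\otimes IH_\tau$, where $IH_\tau$ is the intersection cohomology of the quotient fan at $\tau$. We put $(W_\tau)_i\otimes IH_\tau$ into $A^{(2i-\dim\tau)}$.

Part 1 is now clear, and part 2 is Karu's hard Lefschetz theorem \cite{Karu} for the spaces $IH_\tau$. The cone over a simplex face is not subdivided, so the stalk at this cone is free of rank one. Only the summand with $\tau=0$ contributes to it, and this summand lies in $A^{(0)}$. This gives part 3. By part 2, the spaces $A^{(\leq s)}$ form the perverse filtration of $A$ with respect to $\ell$. Parts 4 and 5 are the relative hard Lefschetz theorem and Poincar\'e duality for this filtration \cite{KaruRel}. They appear in the form used here in \cite[Theorem 1.7 and the preceding paragraph]{AHL}.

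If $P$ is simplicial, then $A=A^{(0)}$, and this subsection is not needed.

\section{From two polytopes to a missing face}

We begin with an example that explains the role of the nerve complex. Let $d\geq4$, let $P$ be a bipyramid over a $(d-1)$-simplex, and let $P'$ be a pyramid over a bipyramid over a $(d-2)$-simplex. In both cases call the apexes of the bipyramid $a$ and $b$. The two polytopes have the same $(d-3)$-skeleton, and it is simplicial. Each has a single affine dependency $\psi$ up to scaling, so each of its $k$-stresses is a multiple of $\psi^k$. For $2\leq k\leq d-2$ this power involves the non-edge $ab$. Thus the faces of dimension at most $k-1$ support no stress in either polytope, and these data cannot tell $P$ from $P'$. The nerve complexes do, because $a$ and $b$ share a facet of $P'$ but not of $P$.

For the rest of this section, $P$ and $P'$ satisfy the hypotheses of Theorem \ref{thm:main}, and $p'$ gives the positions of the vertices of $P'$. The first lemma builds stresses from powers of dependencies, as was done for neighborly polytopes in \cite[Section 5.2]{NZ}.

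\begin{lemma}\label{lm:local}
Let $F\in\N(P)\cup\N(P')$.
\begin{enumerate}
\item The maps $p$ and $p'$ have the same affine dependencies on $F$.
\item If $F$ carries a nonzero dependency, then $p$ and $p'$ have the same affine dependencies on $U=\{u\in V: F\cup u\in\N(P)\cup\N(P')\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\psi$ is a linear form in the variables of $F$, then $\psi^k$ is supported on the common $(k-1)$-skeleton. Since $\partial_h\psi^k=k(\partial_h\psi)\psi^{k-1}$, it belongs to $\Stress_k(P)$ exactly when $\psi$ is a dependency of $p$. The same holds for $P'$, which proves part 1.

Now fix a nonzero dependency $\psi$ on $F$, and let $\phi$ be a linear form in the variables of $U$. The polynomial $\psi^{k-1}\phi$ is again supported on the common skeleton. If $h$ is affine for $P$ or for $P'$, then $\partial_h(\psi^{k-1}\phi)=(\partial_h\phi)\psi^{k-1}$. Part 2 follows in the same way.
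\end{proof}

The use of Alexander duality in the next proof follows the proof of the Perles--Dancis theorem.

\begin{lemma}\label{lm:reduction}
Let $C'$ be a proper face of $P'$ that is minimal among those whose vertex set $M$ does not belong to $\N(P)$. Then $C=\conv\{p(v):v\in M\}$ is a simplicial missing face of $P$, and $k\leq\dim C\leq d-k$.
\end{lemma}

\begin{proof}
Choose a function $y$, affine for $P'$, that is zero on $M$ and positive on $V\setminus M$. By Lemma \ref{lm:local}(1), $y$ is $P$-linear and $C$ is affinely isomorphic to $C'$. The minimality of $C'$ gives $\partial C\subseteq\partial P$, while the relative interior of $C$ lies in the interior of $P$. Put $j=\dim C$. Then $j\leq d-1$, since otherwise $C=P$ and $M=V$.

Let $Z$ be the zero set of $y$ on $\partial P$. It is a union of faces of $P$ with vertices in $M$, so $Z\subseteq C\cap\partial P=\partial C$. Conversely, each facet of $C$ lies in a facet of $P$, on which $y$ is affine. Hence $Z=\partial C$. If $D$ is a facet of $C$, then $y$ vanishes on the smallest face of $P$ containing $D$. That face is a convex subset of $\partial C$, so it equals $D$. Thus $C$ is a missing face.

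Suppose that a proper face $D$ of $C$ is not a simplex, and apply Lemma \ref{lm:local}(2) to its vertex set. The resulting set $U$ contains $M$ and the vertices of all facets of $P$ that contain $D$. Moreover, $y$ agrees on $U$ with an affine function $h$ on $\R^d$. So $h$ vanishes on $D$ and is nonnegative on all facets containing $D$. As $\dim D\leq d-2$, these facets generate the tangent cone of $P$ at $D$, and therefore $h\geq0$ on $P$. But $h$ vanishes on $C$, which meets the interior of $P$, so $h=0$. Then $Z$ contains a facet of $P$, although $\dim Z\leq d-2$. This contradiction shows that $C$ is simplicial.

If $j\leq k-1$, then by Carath\'eodory's theorem some subset of $M$ of size at most $k$ has an interior point of $P$ in its convex hull. This subset belongs to $\N(P')$ but not to $\N(P)$, contrary to the hypothesis. Hence $j\geq k$.

Finally, apply Lemma \ref{lm:nerve} to $y$ on both polytopes. The complex $\N(P')[V\setminus M]$ is homotopy equivalent to $\partial P'\setminus C'$, which is acyclic. The complex $\N(P)[V\setminus M]$ is homotopy equivalent to $\partial P\setminus\partial C$, which by Alexander duality has nonzero reduced homology in degree $d-1-j$. The two complexes have the same $(k-1)$-skeleton, and hence the same reduced homology in degrees at most $k-2$. Therefore $d-1-j\geq k-1$.
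\end{proof}

\section{Stresses detect missing faces}

In this section we prove the following result and deduce Theorem \ref{thm:main} from it.

\begin{theorem}\label{thm:detect}
Let $C=\conv(M)$ be a simplicial missing face of a $d$-polytope $P$, with $1\leq k\leq\dim C\leq d-k$. If $y:V\to\R$ is zero on $M$ and positive on $V\setminus M$, then $\partial_y\lambda\neq0$ for some $\lambda\in\Stress_k(P)$.
\end{theorem}

By linear programming duality, the theorem says that the span of the $(k-1)$-st derivatives of $k$-stresses contains an affine dependency whose restriction to $V\setminus M$ is nonpositive and nonzero. Such a dependency certifies that $C$ is not a face of $P$.

We fix the following notation. Put $j=\dim C$ and $e=d-2k+2$, and place the origin in the relative interior of $C$. An affinely dependent subset of a facet of $P$ is never contained in $M$, because $C$ is simplicial. We can therefore choose the function $\omega$ of Section 3.2 so that
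\[
\omega=0\ \text{ on } M\qquad\text{and}\qquad \omega>0\ \text{ on } V\setminus M.
\]
Let $\Sigma$ and $A$ be the resulting triangulation and algebra.

The induced complex $\Sigma[M]$ is the boundary complex of $C$. Hence $A/(x_u:u\notin M)$ is the algebra of the face fan of $C$ in its $j$-dimensional linear span. It vanishes in degrees above $j$ and has its own degree map $\deg_C$. Define $\gamma\in A_{d-k}$ and $\delta\in A_{d-k+1}$ by
\begin{equation}\label{eq:gamma}
\deg(\gamma\alpha)=\deg_C(\ell^{\,j-k}\alpha)\ \text{ for all }\alpha\in A_k,\qquad \delta=\ell\gamma.
\end{equation}
Since the pairing is perfect and $\deg(\delta\ell^{k-1})=\deg_C(\ell^j)>0$, we have
\begin{equation}\label{eq:support}
x_u\gamma=0\ \text{ for all }u\notin M,\qquad \delta\neq0.
\end{equation}

\subsection{A monotone energy}

For a $\Sigma$-convex function $L$, let $\beta(L)\in A_{k-1}$ be the unique solution of $L^e\beta(L)=\delta$; see Theorem \ref{thm:HR}(1). The \emph{energy} of $L$ is
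\[
\E(L)=(-1)^{k-1}\deg\big(\delta\,\beta(L)\big).
\]
The next lemma is an analog of Rayleigh's monotonicity law for effective resistance. Its proof uses the Hodge--Riemann relations in vertex links, in the way they enter McMullen's inductive proof of the hard Lefschetz theorem.

\begin{lemma}\label{lm:monotone}
Let $L_1\leq L_2$ be $\Sigma$-convex functions that agree on $M$. Then $\E(L_1)\geq\E(L_2)$. The inequality is strict if $L_1<L_2$ everywhere on $V\setminus M$.
\end{lemma}

\begin{proof}
Let $L$ be $\Sigma$-convex, let $\beta=\beta(L)$, and let $u\notin M$. Differentiating $L^e\beta=\delta$ in the direction $x_u$ gives $L^e\dot\beta=-e\,x_uL^{e-1}\beta$. Since $\deg(\delta\dot\beta)=\deg(\beta L^e\dot\beta)$, the derivative of $\E$ in this direction is $-e\,q_u$, where
\[
q_u=(-1)^{k-1}\deg(x_uL^{e-1}\beta^2).
\]
By \eqref{eq:support}, $x_uL^e\beta=x_u\delta=0$. Theorem \ref{thm:HR}(2) with $i=k-1$ now shows that $q_u\geq0$, with equality only if $x_u\beta=0$.

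Suppose that $x_u\beta=0$ for all $u\notin M$. Then the functional $\alpha\mapsto\deg(\beta\alpha)$ on $A_{d-k+1}$ factors through $A/(x_u:u\notin M)$. This algebra vanishes in degree $d-k+1>j$. So $\beta=0$ and $\delta=0$, contradicting \eqref{eq:support}. Thus at every $L$ at least one $q_u$ is positive. Both claims follow by integrating along the segment from $L_1$ to $L_2$.
\end{proof}

\subsection{The energy at a non-simplicial polytope}

By Theorem \ref{thm:dec}(3), the elements of $A^{(s)}$ with $s\neq0$ restrict to zero on $\partial C$. So \eqref{eq:gamma} shows that
\begin{equation}\label{eq:orth}
\gamma \text{ and } \delta \text{ are orthogonal to } A^{(s)} \text{ for all } s\neq0.
\end{equation}
In particular, $\gamma$ and $\delta$ lie in $A^{(\leq0)}$ by Theorem \ref{thm:dec}(5). Let $\gamma_0$ and $\delta_0=\ell\gamma_0$ be their components in $A^{(0)}$. For a $P$-convex function $L$, Theorem \ref{thm:dec}(2) provides a unique $\beta_0(L)\in A^{(0)}_{k-1}$ with $L^e\beta_0(L)=\delta_0$. Put
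\[
\E_0(L)=(-1)^{k-1}\deg\big(\delta\,\beta_0(L)\big).
\]
The rescaling in the following proof is a standard device in the study of degenerating Hodge structures; compare \cite{CKS}.

\begin{lemma}\label{lm:limit}
If $L$ is $P$-convex, then $\E(L+\eps\omega)\to\E_0(L)$ as $\eps\to0^+$.
\end{lemma}

\begin{proof}
Multiplication by $L$ preserves each $A^{(s)}$ and commutes with multiplication by $\omega$, so it commutes with $\omega_+$. By parts 2 and 4 of Theorem \ref{thm:dec} and the primitive decomposition with respect to both operators, $A$ is a direct sum of modules of the form $\R[L,\omega_+]/(L^{a+1},\omega_+^{b+1})$, each centered in degree $d/2$. On each of them $L+\omega_+$ has the hard Lefschetz property, by the Clebsch--Gordan rule. Hence
\begin{equation}\label{eq:iso}
(L+\omega_+)^e:A_{k-1}\to A_{d-k+1}\ \text{ is an isomorphism.}
\end{equation}

Since $\omega$ vanishes on $M$, we have $\omega\delta=0$ by \eqref{eq:support}. The component of this equation in $A^{(2)}$ reads $\omega_+\delta_0=0$. Thus $\omega_+\beta_0(L)\in A^{(2)}_k$ is annihilated by $L^e$. As $e=d+2-2k$, Theorem \ref{thm:dec}(2) gives $\omega_+\beta_0(L)=0$. Consequently,
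\begin{equation}\label{eq:solve}
(L+\omega_+)^e\beta_0(L)=\delta_0.
\end{equation}

Let $T_\eps$ be the operator that multiplies $A^{(s)}$ by $\eps^{-s/2}$. Conjugation by $T_\eps$ multiplies an operator that raises $s$ by $r$ by the factor $\eps^{-r/2}$. Therefore, as $\eps\to0^+$,
\[
T_\eps(L+\eps\omega)T_\eps^{-1}\to L+\omega_+\qquad\text{and}\qquad T_\eps\delta\to\delta_0.
\]
Together with \eqref{eq:iso} and \eqref{eq:solve}, this shows that $T_\eps\beta(L+\eps\omega)\to\beta_0(L)$. Finally, \eqref{eq:orth} gives $\deg(\delta\alpha)=\deg(\delta\,T_\eps\alpha)$ for all $\alpha\in A_{k-1}$, and the lemma follows.
\end{proof}

Strict inequalities can be lost in a limit. We recover the one we need by placing a $\Sigma$-convex function between two $P$-convex ones.

\begin{lemma}\label{lm:strict}
Let $y$ be a $P$-linear function that is zero on $M$ and positive on $V\setminus M$. If $t>0$ and $\ell+ty$ is $P$-convex, then $\E_0(\ell)>\E_0(\ell+ty)$.
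\end{lemma}

\begin{proof}
Choose $\eta>0$ so small that $\eta\omega\leq ty$ on $V$ and that $\ell+\eps\omega$ is $\Sigma$-convex for $0<\eps\leq\eta$. By Lemma \ref{lm:monotone}, $\E(\ell+\eps\omega)$ is strictly decreasing in $\eps$ on this interval. Lemma \ref{lm:limit} then gives $\E_0(\ell)>\E(\ell+\eta\omega)$. For small $\eps>0$, Lemma \ref{lm:monotone} also gives $\E(\ell+\eta\omega)\geq\E(\ell+ty+\eps\omega)$, and the right-hand side tends to $\E_0(\ell+ty)$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:detect}]
Suppose that $\partial_y\Stress_k(P)=0$. If $\psi$ is an affine dependency among the vertices of a facet, then $\psi^k\in\Stress_k(P)$, and so $\partial_y\psi=0$. Hence $y$ is $P$-linear. Since $\Sigma\subseteq\N(P)$, \eqref{eq:dual} gives
\begin{equation}\label{eq:hyp}
yA_{k-1}\subseteq\ell A_{k-1}.
\end{equation}

Put $\beta_0=\beta_0(\ell)$ and $\xi=\gamma_0-\ell^{e-1}\beta_0\in A_{d-k}$. Then $\ell\xi=0$. By \eqref{eq:hyp}, $\deg(\xi y\alpha)=0$ for all $\alpha\in A_{k-1}$, so $y\xi=0$. We also have $y\gamma=0$ by \eqref{eq:support}, and hence $y\gamma_0=0$ by Theorem \ref{thm:dec}(1). It follows that $y\ell^{e-1}\beta_0=0$.

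Use \eqref{eq:hyp} again to write $y\beta_0=\ell\alpha$ with $\alpha\in A_{k-1}$. After passing to components, we may assume that $\alpha\in A^{(0)}_{k-1}$. Then $\ell^e\alpha=y\ell^{e-1}\beta_0=0$, and Theorem \ref{thm:dec}(2) gives $\alpha=0$. Thus $y\beta_0=0$.

For small $t>0$ the function $\ell+ty$ is $P$-convex, and $(\ell+ty)^e\beta_0=\ell^e\beta_0=\delta_0$. So $\beta_0(\ell+ty)=\beta_0(\ell)$, and therefore $\E_0(\ell+ty)=\E_0(\ell)$. This contradicts Lemma \ref{lm:strict}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\N(P')\not\subseteq\N(P)$, and choose $C'$ and $M$ as in Lemma \ref{lm:reduction}. By that lemma, Theorem \ref{thm:detect} applies to $M$ in $P$. Let $y$ be an affine function for $P'$ that is zero on $M$ and positive on $V\setminus M$. Then $\partial_y$ annihilates $\Stress_k(P')=\Stress_k(P)$, contrary to Theorem \ref{thm:detect}. Hence $\N(P')\subseteq\N(P)$, and by symmetry the two complexes are equal.
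\end{proof}

\section{A counterexample to a sign conjecture}

Let $Q$ be a simplicial polytope of dimension at least $2k-1$, let $G$ be a minimal non-face of $\partial Q$ with $k$ elements, and let $F\subset G$ have $k-1$ elements. Conjecture 4.6 of \cite{NZ} asserts that some $k$-stress $\lambda$ on $\partial Q\cup\{G\}$ has $\lambda_G>0$ and $\lambda_{F\cup u}\leq0$ for all $k$-element faces $F\cup u$ of $\partial Q$.

\begin{theorem}\label{thm:signs}
For every $k\geq3$, this conjecture fails for a simplicial $(2k-1)$-polytope with $2k+3$ vertices.
\end{theorem}

From now on $\dim Q=2k-1$. Then $\ell:A(\partial Q)_{k-1}\to A(\partial Q)_k$ is an isomorphism, so $\Stress_k(Q)=0$. Since $\partial Q$ is Cohen--Macaulay, adding $G$ raises the dimension of $A(\partial Q)_k$ by one and leaves $A(\partial Q)_{k-1}$ unchanged. Hence $\partial Q\cup\{G\}$ carries a unique $k$-stress $\lambda^Q$ with $\lambda^Q_G=1$. We first determine how a suitable stellar subdivision affects its signs.

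\begin{lemma}\label{lm:stellar}
Let $H$ be a $k$-element face of $\partial Q$ with $\lambda^Q_H\neq0$, and let $\sigma\supset H$ be a facet. The stellar subdivision of $\partial Q$ at $H$, with new vertex $z$, is the boundary of a polytope $Q'$ with the following property: for every $(k-1)$-subset $E$ of $\sigma$, the weight $\lambda^{Q'}_{E\cup z}$ has the sign of $(-1)^{|E\setminus H|}\lambda^Q_H$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the subdivided complex. Note that $G$ is still a minimal non-face of $\Gamma$. Put $R=\sigma\setminus H$, and let $a$ and $b$ be the barycenters of $H$ and $R$. For a small fixed $\eps>0$, the point $z_0=(1+\eps)a-\eps b$ lies in the hyperplane of $\sigma$. It lies beyond all other facets containing $H$ and beneath the remaining facets. Moving it slightly beyond $\sigma$ and taking the convex hull with $Q$ gives a polytope $Q'$ with boundary complex $\Gamma$.

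We compute the stresses on $\Gamma\cup\{G\}$ when $z$ is placed at $z_0$. In this position $\sigma\cup z$ carries a dependency $\psi$ that is positive on $H$ and negative on $R\cup z$. The polynomial
\[
\lambda'=\lambda^Q-\frac{\lambda^Q_H}{(\psi^k)_H}\,\psi^k
\]
is a stress on $\Gamma\cup\{G\}$ with $\lambda'_G=1$, and its weights on the sets $E\cup z$ have the stated signs.

We claim that $\lambda'$ spans the stress space. Let $\nu$ be a $k$-stress on $\Gamma\cup\{G\}$, and subtract a multiple of $\psi^k$ to obtain a polynomial $\nu'$ with $\nu'_{R\cup z}=0$. Let $\mu$ be the result of setting $x_z=0$ in $\partial\nu'/\partial x_z$. Then $\mu$ has degree $k-1$ and is supported on the ball $D=\overline H*(\lk(H)\setminus\{R\})$, where the link is taken in $\partial Q$. If we take $z_0$ as the origin, then $\mu$ is annihilated by $\partial_{\theta_1},\dots,\partial_{\theta_{2k-1}}$.

The hyperplanes of the facets of $D$ miss $z_0$. So the $\theta_i$ form a linear system of parameters for $D$, and the space of such polynomials $\mu$ has dimension $h_{k-1}(D)$. This is the top $h$-number of the $(k-2)$-ball $\lk(H)\setminus\{R\}$, and hence it is zero. Thus $\partial\nu'/\partial x_z$ is divisible by $x_z$. It is also annihilated by $\partial_\ell$, and looking at the lowest power of $x_z$ shows that it vanishes. Therefore $\nu'$ is a stress on $\partial Q\cup\{G\}$, and $\nu$ is a linear combination of $\lambda^Q$ and $\psi^k$. Since $\nu_H=0$, the claim follows.

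The stress space of $\Gamma\cup\{G\}$ is the kernel of a matrix that depends continuously on the position of $z$. This kernel is one-dimensional both at $z_0$ and for the polytopes $Q'$. So $\lambda^{Q'}\to\lambda'$ as $z$ tends to $z_0$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signs}]
Let $N=\{n_1,\dots,n_{k+1}\}$, and let $Q_0$ be a polytope with boundary complex $\partial\overline G*\partial\overline N$. Then $\lambda^{Q_0}$ is a positive multiple of $\phi^k$, where $\phi$ is the dependency that is positive on $G$ and negative on $N$. Fix $F_0\subset F\subset G$ with $|F_0|=k-2$ and $|F|=k-1$.

The face $H_1=F_0\cup\{n_1,n_2\}$ has positive weight and lies in the facet $\sigma_1=F\cup\{n_1,\dots,n_k\}$. Apply Lemma \ref{lm:stellar} to this pair to obtain a polytope $Q_1$ with new vertex $z_1$. Since $k\geq3$, we have $n_3\in\sigma_1$. Taking $E=F_0\cup n_3$ shows that $H_2=F_0\cup\{n_3,z_1\}$ has negative weight in $\lambda^{Q_1}$.

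The set $F\cup H_2=F\cup\{n_3,z_1\}$ is a face of $\partial Q_1$, so it lies in a facet $\sigma_2$. Apply Lemma \ref{lm:stellar} to $H_2$ and $\sigma_2$ to obtain a polytope $Q_2$ with new vertex $z_2$. Taking $E=F$, for which $|F\setminus H_2|=1$, gives $\lambda^{Q_2}_{F\cup z_2}>0$. Every $k$-stress on $\partial Q_2\cup\{G\}$ with positive weight on $G$ is a positive multiple of $\lambda^{Q_2}$. Hence $Q_2$ is a counterexample.
\end{proof}

This example does not decide the weaker Conjectures 4.2 and 4.4 of \cite{NZ}. We close with a question about the affine type. Theorem \ref{thm:main} suggests that the affine reconstruction theorem of \cite{MNZ} may also have a version for all polytopes.

\begin{question}
Let $2\leq k\leq d/2$, and let $P$ be an arbitrary $d$-polytope without missing faces of dimension $\geq d-k+1$. Does $\Stress_k(P)$ determine $P$ up to affine equivalence?
\end{question}

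{\small
\begin{thebibliography}{99}

\bibitem{AHL} O.~Amini, J.~Huh, and M.~Larson. A decomposition theorem for Lefschetz modules. arXiv:2511.02026.

\bibitem{AB} A.~A.~Ayzenberg and V.~M.~Buchstaber. Moment-angle complexes and polyhedral products for convex polytopes. arXiv:1010.1922.

\bibitem{BBFK} G.~Barthel, J.-P.~Brasselet, K.-H.~Fieseler, and L.~Kaup. Combinatorial intersection cohomology for fans. \emph{Tohoku Math. J.}, 54:1--41, 2002.

\bibitem{BL} P.~Bressler and V.~A.~Lunts. Intersection cohomology on nonrational polytopes. \emph{Compositio Math.}, 135:245--278, 2003.

\bibitem{CKS} E.~Cattani, A.~Kaplan, and W.~Schmid. Degeneration of Hodge structures. \emph{Ann. of Math.}, 123:457--535, 1986.

\bibitem{Dancis} J.~Dancis. Triangulated $n$-manifolds are determined by their $[n/2]+1$-skeletons. \emph{Topology Appl.}, 18:17--26, 1984.

\bibitem{FK} B.~Fleming and K.~Karu. Hard Lefschetz theorem for simple polytopes. \emph{J. Algebraic Combin.}, 32:227--239, 2010.

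\bibitem{Gru} B.~Gr\"unbaum. \emph{Convex polytopes}. Springer, New York, second edition, 2003.

\bibitem{Kalai} G.~Kalai. Some aspects of the combinatorial theory of convex polytopes. In \emph{Polytopes: abstract, convex and computational}, pages 205--229. Kluwer, Dordrecht, 1994.

\bibitem{Karu} K.~Karu. Hard Lefschetz theorem for nonrational polytopes. \emph{Invent. Math.}, 157:419--447, 2004.

\bibitem{KaruRel} K.~Karu. Relative hard Lefschetz theorem for fans. \emph{Adv. Math.}, 347:859--903, 2019.

\bibitem{Lee} C.~W.~Lee. P.L.-spheres, convex polytopes, and stress. \emph{Discrete Comput. Geom.}, 15:389--421, 1996.

\bibitem{McM} P.~McMullen. On simple polytopes. \emph{Invent. Math.}, 113:419--444, 1993.

\bibitem{MNZ} S.~Murai, I.~Novik, and H.~Zheng. Affine stresses, inverse systems, and reconstruction problems. arXiv:2306.09816.

\bibitem{NZ} I.~Novik and H.~Zheng. Reconstructing simplicial polytopes from their graphs and affine $2$-stresses. arXiv:2106.09284.

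\bibitem{NZ2} I.~Novik and H.~Zheng. Affine stresses: the partition of unity and Kalai's reconstruction conjectures. arXiv:2208.06693.

\bibitem{Ziegler} G.~M.~Ziegler. \emph{Lectures on polytopes}. Springer, New York, 1995.

\end{thebibliography}
}
\end{document}
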